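\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\sys}{\operatorname{sys}}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{NNTheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\title[Simple closed geodesics of polynomial length]{Frequencies of simple closed geodesics at lengths polynomial in the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Mirzakhani, the number of simple closed geodesics of length at most $L$ on a hyperbolic surface $X$ of genus $g$ is asymptotic to a multiple of $B(X)L^{6g-6}$. The behaviour of the constants in large genus is known, but only when the limit in $L$ is taken first. We prove that the two limits can be taken together. Uniformly in $L\ge g^5$, a random surface of large genus carries
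$(1+o(1))\sqrt{\pi/(24g)}\,B(X)L^{6g-6}$
such geodesics. Here $X$ is distributed according to the Weil--Petersson measure weighted by $B(X)$.

The analogous formula holds for a set of types of multicurves of total frequency close to one. Thus the large genus statistics of the topological type of a random multicurve are already attained on an individual surface at polynomial length. The proof uses surgeries of Jenkins--Strebel differentials and asymptotics of intersection numbers of $\psi$-classes. It does not use mixing of any flow.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statements of main theorems}

\subsection{Frequencies of multicurves (after M.~Mirzakhani)}
Let $g\ge3$ and $d=6g-6$. Denote by $dX$ the Weil--Petersson volume element on the moduli space $\cM_g$ of closed hyperbolic surfaces. A \textit{multicurve} is a sum $\gamma=m_1\gamma_1+\dots+m_k\gamma_k$ of disjoint, pairwise non-isotopic essential simple closed curves with positive integer weights. Its \textit{type} is its orbit under the mapping class group $\Mod_g$. It is \textit{non-separating} if the complement of $\bigcup\gamma_i$ is connected. Let $N_X(L)$ be the number of multicurves of length at most $L$ on $X$, and let $s_X(L,\gamma)$ be the number of those which have the type of $\gamma$.

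\begin{NNTheorem}[M.~Mirzakhani \cite{Mi:growth}]
For fixed $X$ and $L\to+\infty$ one has
\begin{equation}\label{eq:Mirz}
N_X(L)\sim B(X)L^d,\qquad s_X(L,\gamma)\sim\frac{c(\gamma)}{b_g}\,B(X)L^d .
\end{equation}
Here $B(X)$ is the Thurston measure of the set of measured laminations of length at most $1$, $c(\gamma)=\lim L^{-d}\int s_X(L,\gamma)\,dX$, and $b_g=\int B(X)\,dX=\sum_\gamma c(\gamma)$.
\end{NNTheorem}

The probability measure $\mu_g=B(X)\,dX/b_g$ is the \textit{Mirzakhani measure}. It is the image in $\cM_g$ of the Masur--Veech measure under the conjugacy of~\cite{Mi:earthquake}, and it is the limit of expanding horospheres \cite{Mi:random}, \cite{AH:horo}.

\subsection{Large genera and the order of limits}
V.~Delecroix, \'E.~Goujard, P.~Zograf and A.~Zorich \cite{DGZZ1} identified $c(\gamma)$ with a contribution to the Masur--Veech volume and computed its large genus asymptotics for simple closed curves. Together with the volume asymptotics of A.~Aggarwal \cite{Ag}, their results give
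\begin{equation}\label{eq:freq}
\frac{c(\gamma_{nonsep})}{b_g}\sim\sqrt{\frac{\pi}{24g}}\,,\qquad
\frac{c(\gamma_{sep})}{c(\gamma_{nonsep})}\sim\sqrt{\frac{2}{3\pi g}}\cdot\frac1{4^g}\,,
\end{equation}
where $c(\gamma_{sep})$ is summed over the separating types. In \cite{DGZZ2} they described the whole distribution $c(\gamma)/b_g$. A random multicurve is non-separating and has about $\frac12\log g$ components, and all its weights equal $1$ with probability tending to $\sqrt2/2$.

In these statements $L$ tends to infinity first, and they do not tell how long the curves have to be. A.~Eskin, M.~Mirzakhani and A.~Mohammadi \cite{EMM} obtained a power saving in~\eqref{eq:Mirz} from exponential mixing of the Teichm\"uller flow. Their constants depend on the genus in an unspecified way. The work on random surfaces of large genus concerns another regime. Mirzakhani and B.~Petri \cite{MP} treat bounded lengths. Y.~Wu and Y.~Xue \cite{WX} show that most closed geodesics are simple for $L\ll\sqrt g$ and non-simple for $L\gg\sqrt g$; see also \cite{DS}. As far as we know, formula~\eqref{eq:Mirz} has not been established for any explicit function $L=L(g)$.

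\subsection{Mirzakhani's formula at polynomial lengths}
Let $s_X(L)$ be the number of all simple closed geodesics of length at most $L$ on $X$.

\begin{Theorem}\label{th:simple}
The following relation holds:
$$
\lim_{g\to+\infty}\ \sup_{L\ge g^5}\ \int_{\cM_g}
\left|\frac{s_X(L)}{\sqrt{\pi/(24g)}\;B(X)\,L^{6g-6}}-1\right|d\mu_g(X)=0 .
$$
\end{Theorem}

We call a multicurve \textit{$M$-admissible} if it is non-separating, has at most $\log g$ components, has a component of weight one, and satisfies $\sum(m_i-1)\le M$. The total frequency of these types is arbitrarily close to $1$ when $M$ and $g$ are large (Lemma~\ref{lm:stat}).

\begin{Theorem}\label{th:types}
Fix $M$. Uniformly over $M$-admissible $\gamma$ and over $L\ge g^5$,
$$
\int_{\cM_g}\left|s_X(L,\gamma)-\frac{c(\gamma)}{b_g}B(X)L^d\right|dX=o\big(c(\gamma)L^d\big)
\quad\text{as }g\to+\infty .
$$
\end{Theorem}

The measure $s_X(L,\gamma)\,dX$ is the image in $\cM_g$ of the horoball $\{\ell_X(\gamma)\le L\}$. So these horoballs equidistribute in total variation once $\log L\ge5\log g$.

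\begin{Corollary}\label{cor:law}
Let $L=L(g)\ge g^5$ and let $X$ have law $\mu_g$. Choose uniformly a multicurve of length at most $L$ on $X$. The total variation distance between the law of its type and the law $c(\gamma)/b_g$ tends to $0$ in probability as $g\to+\infty$.
\end{Corollary}

\begin{Remark}
A polynomial lower bound on $L$ is necessary: the theorems fail for $L=O(g^{3/2})$, see Remark~\ref{rm:lower}. We do not determine the optimal exponent. The exceptional surfaces have small Mirzakhani measure, and we do not claim that they have small Weil--Petersson probability. Separating curves enter only as an error term.
\end{Remark}

\subsection{Structure of the paper}
We show that the surface $X$ is almost independent of the type of a random multicurve drawn on it. For this we use surgeries which change the multicurve and keep the surface. In large genus the number of available surgeries is concentrated, so they transport one counting measure to another with a small error.

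Section~\ref{s:ribbon} contains estimates for random ribbon graphs. In Section~\ref{s:flat} we replace $X$ by a measured foliation and state the flat version of the result. In Section~\ref{s:merge} we merge the long components into one. A short component admits only boundedly many merging surgeries, so it needs a different construction, which is given in Section~\ref{s:short}. In Section~\ref{s:hyp} we return to hyperbolic surfaces.

Several ideas are borrowed. Comparing two sets through local modifications is the switching method \cite{MW}. Splitting and merging of cycles is the mechanism of O.~Schramm's work \cite{Sc}. Removing an edge of a ribbon graph is the combinatorial form \cite{ABC} of Mirzakhani's recursion, and we use it as a peeling process \cite{Cu}. The intensity $(\cosh y-1)/y$ below is the one found in \cite{MP} and, for ribbon graphs, in \cite{JL}, \cite{BGL}.

\section{Random ribbon graphs of large genus}\label{s:ribbon}

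\subsection{Volume polynomials}
Consider trivalent metric ribbon graphs of genus $h$ with $n$ labeled faces of lengths $b=(b_1,\dots,b_n)$. Put $\chi=2h-2+n$ and $|b|=\sum b_i$. We mark an origin on each face. This identifies the boundary with a fixed union $\partial$ of circles. Take the Lebesgue measure in edge lengths and origins and divide it by $db$. By Kontsevich's theorem \cite{Ko}, the resulting measure has mass $U_\chi(b)=\frac12b_1\cdots b_nN_{h,n}(b)$, where $N_{h,n}$ is the volume polynomial of \cite{DGZZ1}. Let $\bP_b$ be the normalized measure. Explicitly,
\begin{equation}\label{eq:U}
U_\chi(b)=\frac14\Big(\frac34\Big)^{\chi}(\chi-1)!\sum_{|\nu|=3h-3+n}C(\nu)\prod_{i}\frac{2\,b_i^{2\nu_i+1}}{(2\nu_i+1)!}\,,
\end{equation}
where $C(\nu)=4^h\,3^{-\chi}\,\langle\tau_{\nu_1}\cdots\tau_{\nu_n}\rangle\prod(2\nu_i+1)!!\,/(\chi-1)!$. We use two known estimates:
\begin{equation}\label{eq:C}
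C(\nu)\le(3/2)^n\ \text{ always},\qquad C(\nu)=\tfrac1\pi+O(h^{-1/2})\ \text{ for }n\le h^{1/4}.
\end{equation}
The second follows from Theorem~2 of \cite{GYZ}. The first follows from the bound $C(\nu)\le(3/2)^{n-1}C(0,\dots,0,3h-3+n)$ of \cite[Proposition~1.2]{Ag}, since the last factor is explicit and less than $1$.

Let $U^\bullet_\chi(b)$ be the analogous volume for graphs which may be disconnected.

\begin{Lemma}\label{lm:U}
Let $|\chi-2g+2|\le\log g$ and $n\le5\log g$. There are numbers $A_\chi$ with $A_{\chi-1}/A_\chi=(1+O(g^{-1/2}))/(2d)$ such that
\begin{equation}\label{eq:sinh}
U_\chi(b)=\big(1+O(g^{-1/2})\big)A_\chi\prod_i2\sinh(b_i/2)\quad\text{if }\big||b|-2d\big|\le\log^3g .
\end{equation}
For every $b$ one has $U_\chi(b)=O\big(\sqrt g\,A_\chi\prod2\sinh(b_i/2)\big)$ and $U^\bullet_\chi(b)=(1+O(g^{-1/2}))U_\chi(b)$.
\end{Lemma}

\begin{proof}
Put $E=3\chi$, and let $W_E$ be the coefficient of $t^E$ in $\prod2\sinh(tb_i)$. By \eqref{eq:C}, the sum in \eqref{eq:U} equals $(1+O(g^{-1/2}))W_E/\pi$. Throw $E$ balls into $n$ boxes with probabilities $b_i/|b|$. Then $W_E$ is $2^n|b|^E/E!$ times the probability that every box receives an odd number of balls.

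The boxes with $b_i\le\log^2g$ have total probability $O(g^{-1}\log^3g)$. Their occupation numbers can be replaced by independent Poisson variables of means $b_i/2$, with relative error $g^{-1}(\log g)^{O(1)}$. Given these numbers, the parities in the other boxes are uniform subject to their sum, with relative error $2^ne^{-c\log^2g}$. Hence
$$
W_E=\big(1+O(g^{-1/2})\big)\,\frac{2|b|^E}{E!}\prod_i(1-e^{-b_i}).
$$
This gives \eqref{eq:sinh} with $A_\chi=\frac1{2\pi}(\frac34)^\chi(\chi-1)!\,(2d)^Ee^{-d}/E!$. The general upper bound follows from $W_E\le2^E\prod2\sinh(b_i/2)$.

Finally, fix a monomial in $b$ and a partition of the faces into at least two components. These data determine the value $\chi_v$ of each component. Suppose that $r$ faces lie outside a component with the largest $\chi_v$. The sum $\chi'$ of the other $\chi_v$ lies between $r/3$ and $\chi-\chi/n$. By \eqref{eq:U} and \eqref{eq:C}, the ratio of this term to the connected one is $O\big((3/2)^r/\binom\chi{\chi'}\big)$. There are at most $n^{2r}$ such partitions. The total ratio is therefore at most a constant times $\sum_{r\ge1}(2n^2)^r(n/\chi)^{\lceil r/3\rceil}=O(n^7/g)$.
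\end{proof}

\begin{Lemma}\label{lm:mean}
Let $L\ge g^5$, and let $\gamma$ be $M$-admissible or a separating simple closed curve. Then $\int s_X(L,\gamma)\,dX=(1+o(1))\,c(\gamma)L^d$ uniformly as $g\to+\infty$.
\end{Lemma}

\begin{proof}
By \cite{Mi:growth}, the left-hand side is an integral over $\sum m_ix_i\le L$ of $\prod x_i$ times the Weil--Petersson volumes $V_{h,n}$ of the complementary pieces. The terms of top degree give $c(\gamma)L^d$. The terms of $V_{h,n}$ of degree lower by $2m$ involve $\frac{(2\pi^2)^m}{m!}\langle\tau_\nu\kappa_1^m\rangle$, and $\langle\tau_\nu\kappa_1^m\rangle\le\langle\tau_\nu\tau_2^m\rangle$. By \eqref{eq:C}, their ratio to the top terms is at most $C(3/2)^n(Cg)^mW_{E-2m}/(m!\,W_E)$.

Differentiating $\prod\sinh(tb_i)$ twice shows that $W_{E'-2}\le E'^2W_{E'}/\max b_i^2$ for every $E'$. So all lower terms are negligible when $\max b_i\ge g^3$, in particular when $\sum m_ix_i\ge L/g$. The region $\sum m_ix_i\le L/g$ contributes a fraction at most $g^{-2}$, because the integrand has nonnegative coefficients.
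\end{proof}

\begin{Remark}\label{rm:lower}
For $m=1$ the inequality between correlators is an equality. For a non-separating simple closed curve this term alone gives $\int s_X(L,\gamma)\,dX\ge(1+cg^3/L^2)\,c(\gamma)L^d$ with an absolute constant $c>0$.
\end{Remark}

\subsection{Removing an edge}
There are two ways to remove an edge of length $a$. \textit{Deleting} it cuts its sides $[p,p+a]$ and $[q,q+a]$ out of $\partial$ and splices the four ends. \textit{Unzipping} it slits the edge lengthwise between the corners $p,q$ which are opposite to it at its two ends. This cuts $\partial$ at $p$ and $q$ and reconnects it through two new segments of length $a$. In both cases we smooth the bivalent vertices. We obtain a trivalent graph with faces $b'$, where $b'$ is determined by $(p,q,a)$.

The exceptions, which we call \textit{degenerate} edges, are the loops, the stems of loops (for deleting) and the sides of two-sided faces (for unzipping). A loop is deleted together with its stem.

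\begin{Lemma}\label{lm:palm}
Under $\bP_b$, the expected number of oriented nondegenerate edges with deleting parameters in $dp\,dq\,da$ equals $U^\bullet_{\chi-1}(b')/U_\chi(b)\,dp\,dq\,da$. If only connected results are counted, then $U^\bullet$ is replaced by $U$, and the new graph has conditional law $\bP_{b'}$.

The same holds for unzipping, with the measure on new graphs restricted to those in which the two new segments lie inside edges and do not overlap. For a loop with a stem of length $a$, the intensity is $U_{\chi-1}(b')/U_\chi(b)$ with respect to $da$ and the positions of the loop on its two faces.
\end{Lemma}

\begin{proof}
The edge lengths of the old graph are equivalent to the edge lengths of the new graph, the length $a$, and the positions of two points of attachment. This change of variables is unimodular. If one face is split in two, these two points serve as origins of the new faces. The old origin and the length of one new face then correspond to $p$ and $q$. If two faces are merged, one point serves as the new origin and the other determines the lengths of the old faces. The two old origins then correspond to $p$ and $q$. A loop with its stem has one point of attachment, which serves as the new origin.
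\end{proof}

From now on $n\le3\log g$ and $|b|=2d+O(\log^2g)$. By Lemma~\ref{lm:U}, for $a\le\log^2g$ both ratios in Lemma~\ref{lm:palm} are equal to
\begin{equation}\label{eq:ratio}
\big(1+O(g^{-1/2})\big)\,\frac{e^{(|b'|-|b|)/2}}{2d}\cdot\frac{\prod(1-e^{-b'_i})}{\prod(1-e^{-b_i})}\,.
\end{equation}

\begin{Lemma}\label{lm:step}
Fix a point $p$ on a face of length $y$. Let $l,r$ be the distances from $p$ to the ends of the edge containing it, and let $q\in\partial$ be the point opposite to $p$.

\textup{(a)} Up to $O(e^{-y/4}+g^{-1/2})$ in total variation, $l,r,q$ are independent, $l$ and $r$ are exponential of mean $1$, and $q$ is uniform.

\textup{(b)} Let $y$ stay in a compact subset of $(0,\infty)$. Up to $o(1)$ in total variation, $q$ is uniform and independent of $l$, $r$ and of the length of the stem if the edge is a loop. The joint law of these lengths depends only on $y$.

\textup{(c)} If all $b_i\ge g^{-3/2}$, then all edges have length at least $g^{-3/2}$ with probability $1-O(g^{-1/2})$.
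\end{Lemma}

\begin{proof}
Restrict $q$ to faces longer than $\log^2g$ and to distance more than $\log^2 g$ from $p$. This excludes a fraction $O(g^{-1}\log^3g)$ of $\partial$. In case (a), formula \eqref{eq:ratio} then gives the density $e^{-l-r}/(2d)$ for $l+r\le\min(y/2,\frac14\log^2g)$. This accounts for all the mass up to the stated error.

In case (b) we get the density $e^{-l-r}/(1-e^{-y})$ for $l+r<y$. For a loop with stem $a$ we get the density $e^{-y-a}/(1-e^{-y})$ in the variables $l\in[0,y]$ and $a>0$. These two parts have total mass $1$.

For (c), the intensity \eqref{eq:ratio} of edges between faces $i$ and $j$ is $O\big((1+b_i^{-1})(1+b_j^{-1})/d\big)$. So there are $O(g\epsilon)$ nondegenerate edges shorter than $\epsilon$ on average. The same formula gives $O(n\epsilon)$ such stems. A loop is as long as its face.
\end{proof}

\section{Multicurves transverse to a measured foliation}\label{s:flat}

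\subsection{The flat model}
Almost every measured foliation $F$ has only three-pronged singularities and no leaf joining two of them. Every multicurve $\lambda$ is then realized by closed transversals to $F$, and the realization is unique up to isotopy. These transversals are the core curves of the Jenkins--Strebel differential defined by $\lambda$ and $F$ \cite{GM}. We draw the leaves vertically and write $\ell(\lambda)=i(\lambda,F)$.

The components of $\lambda$ cut the surface into foliated rectangles, each having a singularity on both vertical sides. These rectangles are the edges of a trivalent metric ribbon graph $G(\lambda,F)$, whose faces are the sides of the components. The edge lengths and the twists along the components are linear coordinates of $F$. We call $(\lambda,F)$ \textit{wide} if all edges have length at least $g^{-3/2}$.

Let $\mathfrak m$ be the measure on pairs $(\lambda,F)$ modulo $\Mod_g$ which is induced by $2^{2g-3}$ times the Thurston measure in $F$. Its integer points are square-tiled surfaces, and their count in \cite[Sections~2 and~3]{DGZZ1} gives two facts. First, the set $\{\ell\le R\}$ has measure $c(\gamma)R^d$ within the type $\gamma$. Second, the lengths $x=(x_1,\dots,x_k)$ of ordered oriented non-separating curves have density
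\begin{equation}\label{eq:density}
2^{2g-2}\,U_{2g-2}(x_1,x_1,\dots,x_k,x_k)\big/(x_1\cdots x_k).
\end{equation}
Given $x$, the graph has law $\bP_{(x,x)}$ and the twists are uniform. We denote this conditional law by $\bP_x$. The separating types are covered by $U^\bullet-U$.

The Thurston measure is $\Mod_g$-invariant. So an invariant function of $(\lambda,\lambda',F)$ may be summed over either multicurve and then integrated over the other, with the same result. We use this \textit{mass transport} repeatedly.
\smallskip

\noindent\textbf{Surgery along an edge.}
Take an edge of length $a$ which is not a loop. Replace the horizontal sides of its rectangle by the vertical sides, and push these slightly past the singularities. We obtain closed transversals $\lambda'$, which are disjoint from $\lambda$ up to isotopy, with $\ell(\lambda')=\ell(\lambda)-2a$. In the opposite direction, we can lead two strands along an edge of $G(\lambda',F)$, as when it is unzipped. This produces a multicurve $\lambda$ and an edge of the same length, and the surgery along that edge returns $\lambda'$.

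\subsection{Statistics of lengths}
Put $t=\ell(\lambda)-d$ and $\bM_0=e^{-t}\mathfrak m/(b_gd^d)$. Under $\bM_0$ the variable $t$ is independent of the type. Its density is bounded and tends to $1$. Define
$$
\rho_m(x)=e^{-(m-1)x}(1-e^{-x})^2/x,\qquad\varrho(y)=(\cosh y-1)/y .
$$
The \textit{excess} of $\lambda$ is $\sum(m_i-1)x_i$. We call $\lambda$ \textit{regular} if it is non-separating, has at most $\log g$ components and has excess at most $\log^2g$. By \eqref{eq:sinh} and \eqref{eq:density}, the lengths of a regular multicurve of given type have density proportional to $(1+O(g^{-1/2}))\prod\rho_{m_i}(x_i)$ for bounded $t$.

Let $\bM_j$ be the measure on tuples $(\lambda,\delta_1,\dots,\delta_j,F)$ with the same weight $e^{-t}/(b_gd^d)$, where $t=\ell(\lambda)-d$ as before. Here the $\delta_i$ are distinct disjoint simple closed curves which are disjoint from $\lambda$ and are not among its components. Put $y_i=\ell(\delta_i)$.

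\begin{Lemma}\label{lm:stat}
Let $(t,y)$ range over a compact subset of $\R\times(0,\infty)^j$.

\textup{(a)} Outside a set of $\bM_j$-measure $o(1)$, the multicurve $\lambda$ is regular and $\lambda+\sum\delta_i$ is non-separating and wide.

\textup{(b)} The distribution of $(t,y)$ under $\bM_j$ tends to $dt\prod\varrho(y_i)\,dy_i$ in total variation.

\textup{(c)} The $\bM_0$-intensity of components of weight $m$ and length $x$ in regular multicurves is $O(\rho_m(x))$.

In particular, the total frequency of the $M$-admissible types tends to $1$ when $g\to+\infty$ and then $M\to+\infty$.
\end{Lemma}

\begin{proof}
Let $k$ be the number of components. The mod-Poisson theorem of \cite{DGZZ2} states that $\E z^k$ is of order $g^{(z-1)/2}$ for $0<z<8/7$. Taking $z=1.1$, we see that $k>\log g$ has probability $O(g^{-c})$ and that $\E k^p=O(\log^pg)$. By Lemma~\ref{lm:U}, the separating multicurves with $k\le2\log g$ have probability $O(g^{-1/2})$. By the general upper bound in that lemma, those non-separating multicurves with $k\le 2\log g$ whose excess exceeds $\log^2g$ have probability $g^{O(1)}e^{-\frac12\log^2g}$.

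The map $(\lambda,\delta)\mapsto\lambda+\sum\delta_i$ is at most $k^j$-to-one and changes the weight by a bounded factor. The Cauchy--Schwarz inequality gives (a), except for wideness.

Adding an unoriented curve of length $y$ multiplies \eqref{eq:density} by $(1+o(1))\varrho(y)$. This gives (b). It also gives (c), since $e^{-mx}\varrho(x)=\frac12\rho_m(x)$. We have $\sum_m\rho_m\le1$, so components shorter than $g^{-3/2}$ are unlikely, and wideness follows from Lemma~\ref{lm:step}(c). The last assertion follows from $\sum_{m\ge2}\int\rho_m<\infty$.
\end{proof}

Below, $f\ge0$ is a Lipschitz function of $t$ with compact support and integral $1$.

\begin{Lemma}\label{lm:lengths}
Fix $K\ge0$, weights $m_1,\dots,m_j$, and intervals $J_i$ with $\int_{J_i}\rho_{m_i}<\infty$. Let $0\le r<\log g$. Consider the non-separating multicurves which consist of $j$ components with weights $m_i$ and lengths $y_i\in J_i$, and of $r+1$ components of weight one longer than $K$. Give them the probability measure proportional to $f\,\bM_0$. Choose one of the last $r+1$ components with probability proportional to its length. Denote its length by $x_0$ and the other lengths by $x_1,\dots,x_r$.

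For $\epsilon\le\frac12$, the event $x_1+\dots+x_r\le(1-\epsilon)d$ has probability at least $1-C\epsilon-o(1)$, with an absolute constant $C$. Conditioned on it, the law is within $o(1)$ of the following product law conditioned on the same event. The variables $t$, $y_i$, $x_i$ are independent, with densities proportional to $f$, to $\rho_{m_i}$ on $J_i$, and to $\rho_1$ on $(K,d)$ respectively. Under the product law the event has probability at least $1/20$.
\end{Lemma}

\begin{proof}
A large excess is negligible, as in the previous proof. The joint density is then proportional to
$$
(1+o(1))\,f(t)\prod\rho_{m_i}(y_i)\prod_{i\ge1}\rho_1(x_i)\cdot(1-e^{-x_0})^2\,\mathbf 1_{x_0>K},
$$
where $x_0$ is determined by the other variables. Note that $\int_K^d\rho_1\sim\log g$. Under the product law, all $x_i$ are less than $d/8$ with probability at least $\frac18-o(1)$. In that case their sum has mean at most $(\frac18+o(1))d$. This gives the bound $1/20$.

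Hence the true law is dominated by a constant times the product law. The probability of $x_0<\epsilon d$ is the expected fraction of length carried by those of the $r+1$ components which are shorter than $\epsilon d$. By the domination, it is $O(\epsilon)$.
\end{proof}

\subsection{The flat theorem}
Let $\psi(\lambda,F)\in[0,1]$ be a $\Mod_g$-invariant measurable function which does not depend on the weights of $\lambda$. We say that $\psi$ is \textit{slowly varying} if
$$
|\psi(\lambda,F)-\psi(\lambda',F)|\le1/g
$$
whenever $\lambda$ and $\lambda'$ are disjoint, wide, and of length at most $2d$.

\begin{Theorem}\label{th:flat}
Let $\psi=\psi_g$ be slowly varying functions. Suppose that there is a number $\bar\psi$ such that $\int\psi f\,d\bM_0\to\bar\psi$ for every $f$. Then, for any sequence of $M$-admissible types $\gamma_g$ and every $f$, the average of $\psi$ over the type $\gamma_g$ with respect to $f\,\bM_0$ tends to $\bar\psi$.
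\end{Theorem}

We fix such functions $\psi$ in the next two sections.

\section{Merging the long components}\label{s:merge}

Denote by $u(x)$ the mean of $\psi$ under $\bP_x$.

\begin{Lemma}\label{lm:merge}
Let $I=[x,x+w]$, where $x\ge1$ and $w$ is of order $x^{9/10}$. Let $z$ be a vector of at most $\log g$ lengths, all at least $g^{-3/2}$. Suppose that $|z|+S=d+O(\log^2g)$ and $S-x-w\ge\epsilon d/2$. Then
$$
\left|\int f(t)\Big(\frac1w\int_Iu(z,v,S+t-v)\,dv-u(z,S+t)\Big)dt\right|\le C_f\,\epsilon^{-1/2}x^{-1/6}.
$$
\end{Lemma}

\begin{proof}
We may assume that $x$ is large. Put $\eta=x^{-1/3}$ and $S_t=S+t$.

Under $\bP_{(z,v,S_t-v)}$, let $\gamma_1,\gamma_2$ be the last two curves. Let $n_+$ be the number of edges of length at most $\eta$ which separate the left side of $\gamma_1$ from the left side of $\gamma_2$. The surgery along such an edge merges these curves into an oriented curve $\gamma$, and the multicurve stays non-separating.

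Under $\bP_{(z,S_t)}$, let $\gamma$ be the last curve. Let $n_-$ be the number of nondegenerate oriented edges of length at most $\eta$ with the following properties. Both opposite corners lie on the right side of $\gamma$, the unzipped graph is connected, and the first of the two new faces has length in $I$. The opposite surgery sends the edges counted by $n_-$ injectively to edges counted by $n_+$.

By Lemma~\ref{lm:palm} and \eqref{eq:ratio}, we have $\E n_\pm=(1+O(\eta))\bar n_\pm$, where
$$
\bar n_+=\frac{v(S_t-v)\eta}{2d}\,,\qquad\bar n_-=\frac{S_t\,w\,\eta}{2d}\,.
$$
For $n_-$ we also use Lemma~\ref{lm:step}(a), which shows that the restriction on the two new segments fails with probability $O(\eta)$.

To bound the second moment, remove one counted edge. Any other counted edge at combinatorial distance more than $2$ from it is a nondegenerate edge of the new graph, with the same parameters. Apply Lemma~\ref{lm:palm} to the new graph, with $U^\bullet$. The faces involved have length at least $x/2$, so the intensity is at most $(1+O(\eta))/(2d)$. Thus $\E n_\pm^2\le(1+O(\eta))\bar n_\pm^2+O(\bar n_\pm)$, and
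\begin{equation}\label{eq:conc}
\E\,\big|n_\pm/\bar n_\pm-1\big|=O\big(\eta^{1/2}+\bar n_\pm^{-1/2}\big)=O\big(\epsilon^{-1/2}x^{-1/6}\big).
\end{equation}

Now consider the measure $w^{-1}f(t)\,dt\,dv\,\bP_{(z,v,S_t-v)}$ with $v\in I$, and give mass $1/\bar n_+$ to each edge counted by $n_+$. The densities \eqref{eq:density} before and after merging are $\kappa e^{S_t}/(v(S_t-v))$ and $\kappa e^{S_t}/S_t$, with the same $\kappa$, up to factors $1+O(\eta)$. The surgery changes $t$ by at most $2\eta$. By mass transport, the restriction of our measure to the image of the injection agrees, up to $O_f(\eta)$ in total variation, with $f(t)\,dt\,\bP_{(z,S_t)}$ with mass $1/\bar n_-$ on each edge counted by $n_-$. In particular the image carries all the mass except $O_f(\eta)$.

By \eqref{eq:conc}, we obtain a coupling of the two probability measures in the lemma, up to the stated error, in which the two multicurves differ by one surgery. Both are wide with probability $1-O(g^{-1/2})$, and $\psi$ is slowly varying.
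\end{proof}

Fix $K\ge1$. A component is \textit{small} if its weight is at least $2$ or its length is at most $K$. Otherwise it is \textit{large}. For a finite multiset $\mathbf m$ of weights, let $a_{\mathbf m}(r)$ be the average of $\psi$, with respect to $f\,\bM_0$, over the non-separating multicurves which have $r+1$ large components and whose small components have the weights $\mathbf m$.

\begin{Proposition}\label{pr:merge}
For fixed $K$ and $\mathbf m$, uniformly in $r<\log g$,
$$
|a_{\mathbf m}(r)-a_{\mathbf m}(0)|\le C_fK^{-1/10}+o(1).
$$
The constant $C_f$ does not depend on $K$ or $\mathbf m$.
\end{Proposition}

\begin{proof}
Apply Lemma~\ref{lm:lengths} with $\epsilon=K^{-1/10}$. The limit law of $(t,y)$ does not depend on $r$. Divide $(K,\infty)$ into intervals $[x,x+x^{9/10}]$. Under the product law,
$$
\E\sum_{i=1}^r x_i^{-\alpha}=O(K^{-\alpha})\quad\text{for }\alpha=\tfrac1{10},\tfrac16 .
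$$
So, at the cost of $O(K^{-1/10})$, we may assume that each $x_i$ is uniform in its interval, and that the right endpoints of these intervals have sum at most $(1-\epsilon)d$. Now merge $x_r,\dots,x_1$ into $x_0$ one after another by Lemma~\ref{lm:merge}. The expected sum of the errors is $O_f(\epsilon^{-1/2}K^{-1/6})=O_f(K^{-1/10})$.
\end{proof}

\section{Removing the short components}\label{s:short}

The aim of this section is the following statement. In it, $\psi$ is evaluated at $\lambda+\sum\delta_i$.

\begin{Proposition}\label{pr:short}
For every $j\ge0$ and every continuous $\phi$ with compact support in $\R\times(0,\infty)^j$,
$$
\int\psi\,\phi(t,y)\,d\bM_j\longrightarrow\bar\psi\int\phi(t,y)\,dt\prod\varrho(y_i)\,dy_i .
$$
\end{Proposition}

We will modify $\lambda$ near $\delta_j$ so that it crosses $\delta_j$ many times and becomes much shorter. A pair $(\lambda,\delta_j)$ then has small weight compared with its image. Hence the mass which arrives at a given multicurve is a sum of many small terms, and we show that this sum is concentrated.

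\subsection{Neighborhoods of short curves}
The \textit{$\lambda$-length} of a path is its $F$-measure plus the number of its crossings with $\lambda$. Choose a point $p_i\in\delta_i$ uniformly for each $i$. The \textit{extents} of a rectangle crossed by a leaf are the distances from the leaf to its two vertical sides.

\begin{Lemma}\label{lm:local}
Fix $j,H,R$. Fix the lengths of all curves, with $\lambda$ regular, $\lambda+\sum\delta_i$ non-separating, and $(t,y)$ in a compact set. With probability $1-o(1)$ there are disjoint sets $W_1,\dots,W_j$ with the following properties.

\textup{(a)} The set $W_i$ deformation retracts to $\delta_i$ and contains all points at $\lambda$-distance at most $R$ from $\delta_i$.

\textup{(b)} It is a finite union of rectangles and of disjoint arcs of $\lambda$, called \textup{sites}. The sites have length $g^{1/4}$ and lie on components of weight one. The first $H$ crossings of the leaf through $p_i$ with $\lambda$, in each direction, are the midpoints of $2H$ different sites.

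The patterns of rectangles in the sets $W_i$, together with their widths, converge in total variation to independent limits. The law of the $i$-th limit depends only on $y_i$. In the limit, the extents of the rectangles between the $2H$ crossings, other than the two rectangles adjacent to $\delta_i$, are independent exponential variables of mean $1$.
\end{Lemma}

\begin{proof}
We reveal $G(\lambda+\sum\delta_i,F)$ step by step. In a step we choose a point of the current boundary and delete the edge through it. The arc of $\lambda$ centered at the opposite point $q$ becomes a new site. By Lemma~\ref{lm:palm}, the remaining graph again has a law $\bP_{b'}$, so Lemma~\ref{lm:step} applies at each step.

We start on the two sides of each $p_i$. These steps absorb the faces of the curves $\delta_i$ into long faces. Next we follow the leaves through the points $p_i$, each time starting on the other side of the last site. Then we perform $R+1$ rounds. In each round we reveal all edges within distance $R$, in the graph, of the parts of $\delta_i$ and of $\lambda$ reached so far, on both sides of these curves. To do so, we take steps at the points where the boundary was spliced. Such a step advances by two independent exponential lengths and creates two new splice points. So a round is dominated by finitely many Yule processes run for a bounded time, and the total number of steps is tight.

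Consider any bounded number of steps. With probability $1-o(1)$, every $q$ lies on a face longer than $g^{1/2}$, at distance at least $g^{1/2}$ from all earlier sites, while the revealed widths are less than $g^{1/5}$. Components of weight at least $2$ are too short to contain $q$. This proves (b) and the convergence.

Each step attaches a strip to the explored set along one side, and attaches a new site along the opposite side. This does not change the homotopy type, which proves (a).
\end{proof}

\subsection{Nested surgeries}
Fix a large integer $H$, and write $\delta=\delta_j$ and $p=p_j$. For $1\le i\le H$, take the segment of the leaf through $p$ which ends at its $i$-th crossing with $\lambda$ in each direction. Let $Q_i$ be the maximal rectangle swept out by parallel segments, and let $r_i^\pm$ be its extents. Put
$$
s=2\sum_{i=1}^H(r_i^++r_i^-).
$$
In the situation of Lemma~\ref{lm:local}, perform the surgeries along $Q_1,\dots,Q_H$ in this order. After the first $i-1$ of them, $Q_i$ is an edge. The result is a multicurve $\lambda'$ with $\ell(\lambda')=\ell(\lambda)-s$. It has $H$ nested caps on each side of $p$, and each cap crosses $\delta$ once.

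Up to the first two rectangles, $r_i^\pm$ is a minimum of $2i-2$ independent exponential variables. The sum of these minima over $2\le i\le H$ has mean $\frac12\log H+O(1)$. Its variance is $O(\log H)$, because the covariance of the terms $i\le k$ equals $(2k-2)^{-2}$. So $s/\log H\to2$ in probability under the limit law, as $H\to+\infty$, uniformly for $y_j$ in a compact set. Let $\kappa_{y_j}$ be the limit law of $s$ \textit{restricted} to the interval
$$
J=\big[\tfrac32\log H,\ \tfrac52\log H\big].
$$
Its mass is at least $1-\epsilon_H$, where $\epsilon_H\to0$.

Let $D$ be a small neighborhood of the union of the $Q_i$ and of all rectangles adjacent to $\delta$. The multicurves $\lambda$ and $\lambda'$ agree outside $D$. The intrinsic diameter of $D$, for both the $\lambda$-length and the $\lambda'$-length, is at most a number $R_0$ which depends only on $H$ and on the support of $\phi$.

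We call a configuration \textit{good} if the conclusions of Lemma~\ref{lm:stat}(a) and of Lemma~\ref{lm:local} hold with $R=2R_0+2$, if $s\in J$, and if all multicurves in the chain
$$
\lambda+\delta_1+\dots+\delta_j,\quad\lambda+\delta_1+\dots+\delta_{j-1},\quad\dots,\quad\lambda'+\delta_1+\dots+\delta_{j-1}
$$
are wide. The last condition holds with probability $1-o(1)$. Indeed, the new edges meet $D$, so their widths, truncated at $1$, are positive functions of the pattern in $W_j$. This pattern converges in total variation.

For a good configuration, $\psi$ changes by at most $(H+1)/g$ along the chain. The rectangles adjacent to $\delta_1,\dots,\delta_{j-1}$ are unchanged, so these curves are disjoint from $\lambda'$ and are not among its components.

\begin{Lemma}\label{lm:preimage}
Fix $(\lambda',\delta_1,\dots,\delta_{j-1},F)$, and consider the good configurations which produce it.

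\textup{(a)} For a given $\delta$ there are at most $2H$ possible multicurves $\lambda$.

\textup{(b)} If $(\lambda,\delta,p)$ and $(\lambda^*,\delta^*,p^*)$ are two such configurations and $\delta$ is not isotopic to $\delta^*$, then their regions $D$ and $D^*$ are disjoint.
\end{Lemma}

\begin{proof}
The curves $\lambda'$ and $\delta$ form no bigon. Indeed, the two sides of a bigon would be homotopic transversal arcs, so they would have equal measure. But $\delta$ has bounded length, while an arc of $\lambda'$ between two crossings contains almost half of a site. Hence the $2H$ crossings are determined by the isotopy classes. We recover $\lambda$ by cutting $\lambda'$ at the crossings and rejoining the ends on each side of $\delta$, in nested pairs around the gap which contains $p$. There are $2H$ gaps, which proves (a).

For (b), realize both configurations with the same transversal $\lambda'$. Suppose that $D^*$ meets $D$. The $\lambda$-length and the $\lambda'$-length agree outside $D$, so all of $D^*$ lies within $\lambda$-distance $2R_0$ of $\delta$. Then $\delta^*\subset W_j$. Since $W_j$ retracts to $\delta$, the two curves are isotopic.
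\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:short}]
We use induction on $j$. The case $j=0$ is the hypothesis of Theorem~\ref{th:flat}. Let $\phi\ge0$, and write $y=(y',y_j)$.

Push the measure $\phi\,\bM_j$, with a uniform point $p$ and restricted to good configurations, forward to $(\lambda',\delta_1,\dots,\delta_{j-1},F)$. By mass transport, the image is $Z\,\bM_{j-1}$. Here $Z$ is the sum of $e^{-s}\phi$ over the preimages $(\lambda,\delta)$, integrated over the good points $p$. We compare $Z$ with the continuous function
$$
h(t,y')=\iint\phi(t+s,y',y_j)\,\kappa_{y_j}(ds)\,\varrho(y_j)\,dy_j .
$$
Let $\|h\|^2$ be the integral of $h^2$ with respect to $dt\prod_{i<j}\varrho(y_i)\,dy_i$. Lemmas~\ref{lm:stat} and~\ref{lm:local} give
$$
\int h^2\,d\bM_{j-1}\to\|h\|^2,\qquad\int Zh\,d\bM_{j-1}\to\|h\|^2 .
$$

The integral of $Z^2$ is a sum over pairs of preimages. Consider first the pairs with isotopic $\delta$ and $\delta^*$. By Lemma~\ref{lm:preimage}(a), they contribute at most
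$$
2H\cdot H^{-3/2}\sup\phi\int Z\,d\bM_{j-1}=O_\phi(H^{-1/2}).
$$
For the other pairs the regions $D$ and $D^*$ are disjoint, so we can undo both surgeries at once. We obtain a multicurve $\tilde\lambda$ of length $\ell(\lambda')+s+s^*$ which is disjoint from $\delta$, $\delta^*$ and the $\delta_i$ with $i<j$. None of these curves is a component of $\tilde\lambda$. The rectangles at $p$ and $p^*$, and hence $s$ and $s^*$, are the same for $\tilde\lambda$ as for $\lambda$ and $\lambda^*$.

The pair of preimages is determined by $(\tilde\lambda,\delta,p,\delta^*,p^*)$. By mass transport, these pairs contribute at most
$$
\int\phi(t-s^*,y',y_j)\,\phi(t-s,y',y_j^*)\,\mathbf 1_{s,s^*\in J}\,d\bM_{j+1},
$$
averaged over $p$ and $p^*$. By the independence in Lemma~\ref{lm:local}, this tends to $\|h\|^2$.

Therefore $\limsup\int(Z-h)^2\,d\bM_{j-1}=O_\phi(H^{-1/2})$. Both functions are supported on a set of measure $O_\phi(\log H)$, so
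$$
\limsup_{g\to+\infty}\int|Z-h|\,d\bM_{j-1}=O_\phi\big(H^{-1/4}\log^{1/2}H\big).
$$
It follows that $\int\psi\phi\,d\bM_j$ and $\int\psi h\,d\bM_{j-1}$ differ by $o(1)$ plus a quantity which tends to $0$ as $H\to+\infty$. The integrals of $\phi$ and of $h$ differ by $O_\phi(\epsilon_H)$. Apply the induction hypothesis to $h$, and let $H\to+\infty$.
\end{proof}

\subsection{Proof of the flat theorem}

\begin{proof}[Proof of Theorem~\ref{th:flat}]
Fix $K$. Consider the point process formed by the weights and lengths $(m,y)$ of the small components. A multicurve with $j$ marked components has the form $\lambda+\sum m_i\delta_i$. Apply Proposition~\ref{pr:short} to test functions containing the factor $f(t+\sum m_iy_i)\,e^{-\sum m_iy_i}$. It shows that, on compact sets, the factorial moment measures of this process under $\psi f\,\bM_0$ converge to $\bar\psi$ times those of the Poisson process of intensity $\frac12\rho_m(y)\,dy$. The same holds with $\psi$ and $\bar\psi$ replaced by $1$.

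The total intensity of small components is finite, and by Lemma~\ref{lm:stat}(c) no mass escapes from compact sets. Consider the event that the small components have the weights $\mathbf m$. By inclusion--exclusion, it has positive limit probability, and the average of $\psi$ over it tends to $\bar\psi$. By Lemma~\ref{lm:stat}(a), this average is a convex combination of the numbers $a_{\mathbf m}(r)$ with $r<\log g$, up to $o(1)$. Proposition~\ref{pr:merge} now gives
$$
|a_{\mathbf m}(r)-\bar\psi|\le2C_fK^{-1/10}+o(1)\quad\text{uniformly in }r<\log g .
$$

Apply Lemma~\ref{lm:lengths} to the type $\gamma_g$, with the lower bound $0$ for the lengths of the components of weight one. It shows that the number of components shorter than $K$ is tight, and that a large component exists with probability $1-o(1)$. So, up to an arbitrarily small error, the average of $\psi$ over $\gamma_g$ is a convex combination of numbers $a_{\mathbf m}(r)$ with $\mathbf m$ in a fixed finite set. Let $K\to+\infty$.
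\end{proof}

\section{From measured foliations to hyperbolic surfaces}\label{s:hyp}

Fix $L\ge g^5$ and put
$$
T=g^{-3/2}L/d,\qquad\sigma=\exp(-g\log^2L).
$$
Note that $T/(g^2\log^2L)\to+\infty$ uniformly in $L$. We write $\sys X$ for the systole of $X$.

\subsection{Shear coordinates}
Given $(\lambda,F)$, take one ideal triangle for each vertex of $G(\lambda,F)$. Glue the triangles across each edge of length $a$ with shear $aL/d$. Complete the resulting pieces, and glue them along $\lambda$ with the twists of $(L/d)F$. Denote the hyperbolic surface obtained by $X=\Theta(\lambda,F)$.

The curves of $\lambda$ and the sides of the triangles form a maximal lamination $\hat\lambda$. Its horocyclic foliation is $(L/d)F$. We use the following results of W.~Thurston \cite{Th}, F.~Bonahon \cite{Bo} and Y.~S\"ozen and Bonahon \cite{SB}. For fixed $\hat\lambda$, the shears and twists identify the Teichm\"uller space with an open convex cone of dimension $d$. They take the Weil--Petersson form to a constant multiple of the Thurston form. Finally, $\ell_X(\eta)\ge(L/d)\,i(\eta,F)$ for every closed curve $\eta$, with equality for the components of $\lambda$.

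Hence $(\lambda,F)\mapsto(\lambda,X)$ takes $(L/d)^d\,\mathfrak m$ locally to the Weil--Petersson measure. The constant can be checked on a pants decomposition, where the integral Dehn--Thurston coordinates form a lattice of index $2^{2g-3}$.

This map is injective on wide pairs. Indeed, all shears are then at least $T$, so the orthogeodesics dual to the edges have length $O(e^{-T/2})$. By the collar lemma, such short orthogeodesics are pairwise disjoint. So $(\lambda,X)$ determines the triangulation, and then $F$.

\begin{Lemma}\label{lm:add}
Let $\lambda^+$ be obtained from $\lambda$ by adding disjoint curves. Suppose that $(\lambda,F)$ is wide and that $\ell(\lambda^+)\le4d$. If one of the surfaces $X=\Theta(\lambda,F)$ and $X^+=\Theta(\lambda^+,F)$ has systole at least $\sigma/4$, then their Teichm\"uller distance is at most $e^{-T/2}$ for large $g$.
\end{Lemma}

\begin{proof}
The edges of $G(\lambda^+,F)$ are concatenations of edges of $G=G(\lambda,F)$, so $(\lambda^+,F)$ is wide too.
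\smallskip

\noindent\textbf{The coordinates are close.}
We work in the universal cover of $X$. Normalize two adjacent triangles of $\hat\lambda$ as $\Delta_v=(-1,0,\infty)$ and $\Delta_w=(0,e^a,\infty)$, where $a\ge T$. The transitions to the next two normalizations are $x\mapsto e^a(1+x)$ and $x\mapsto e^ax/(1+x)$. Both map $[1,\infty]$ into $[e^a/2,\infty]$.

Consider a geodesic which lifts a closed path in $G$ and passes from $v$ to $w$. By the above, its forward endpoint lies in $[e^a/2,\infty]$. Seen from the center of $\Delta_v$, this endpoint is within $O(e^{-T})$ of one vertex of $\Delta_v$. The three edges at $v$ correspond to the three different vertices.

Two consequences follow. First, the triangle of $\hat\lambda^+$ corresponding to $v$ is $O(e^{-T})$-close to $\Delta_v$, since its vertices are endpoints of such geodesics leaving $v$ by the three edges. Second, a lift of a component of $\lambda^+$ which follows the edge $vw$ passes within $O(e^{-T})$ of tangency points of the inscribed circles of $\Delta_v$ and $\Delta_w$. The first point is $i$ or $-1+i$, and the second is $e^ai$ or $e^a(1+i)/2$. In all cases they are at distance $a+O(e^{-T})$.

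Each shear or twist of $\hat\lambda^+$ is a signed distance, along a closed leaf, between the horocycles through the tangency points of two triangles. Summing the estimates over the edges passed, we see that the coordinates of $X$ and of $X^+$ relative to $\hat\lambda^+$ differ by $O(Le^{-T})$.
\smallskip

\noindent\textbf{The surfaces are close.}
Join the two points by a segment in these coordinates. Along it, the shears lie between $1$ and $O(L)$, and the twists may be taken to be $O(L)$. A shear is the logarithm of a cross-ratio. For a twist, place the closed leaf at $(0,\infty)$ and the two triangles at $(\infty,u,u')$ and $(0,v,v')$, with $u$ and $v'$ the outer vertices of the two spirals. The twist is then
$$
\log|(u-u')/u|+\log|(v-v')/v'|+\log|u/v| ,
$$
and each of the three terms is $O(L)$.

A cross-ratio $z$ is a holomorphic map from the Teichm\"uller space to $\mathbb C\setminus\{0,1\}$. The Poincar\'e density of the target is at least $c/(|z|(1+|\log|z||))$, see \cite{He}. So the differential of each coordinate has Teichm\"uller norm $O(L)$. Where the systole is at least $\sigma/8$, the mean value inequality bounds the Teichm\"uller norm of a vector by $O(1/\sigma)$ times its Weil--Petersson norm.

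Thus the differential of the coordinate map, from the Weil--Petersson metric to the Euclidean one, has norm $O(gL/\sigma)$. Its determinant is at least $2^{-2g}$, because the integer points form a lattice of covolume at least $1$. So its inverse has norm at most $(CgL/\sigma)^d=\exp(O(g^2\log^2L))$, which is $e^{o(T)}$. Starting from the endpoint of large systole, we conclude that the segment stays in $\{\sys\ge\sigma/8\}$ and has length at most $e^{-T/2}$.
\end{proof}

\subsection{The set of all multicurves}

\begin{Lemma}\label{lm:lattice}
If $\sys X\ge\sigma$ and $L'\ge L/2$, then $N_X(L')\le(1+o(1))B(X)L'^d$.
\end{Lemma}

\begin{proof}
Take a pants decomposition of $X$ with curves of length $O(g)$ \cite{Bu}. The cones of the associated standard train tracks \cite{PH} cover the space of measured laminations and have disjoint interiors. Each track has $O(g)$ branches, which can be realized with length $O(g+\log(1/\sigma))$.

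A cone of dimension $d$ contains $d$ independent vertex cycles, and these have weights at most $2$. Their parallelepiped contains a fundamental domain $\Pi$ of the lattice of integral weights, of Thurston measure $1$. The length function is convex on each cone \cite[Appendix~A]{Mi:thesis}. So on $\lambda+\Pi$ it exceeds $\ell_X(\lambda)$ by at most $R=O(g^3\log^2L)$.

Assign each multicurve to one cone containing it. The sets $\lambda+\Pi$ are then disjoint up to measure zero, so $N_X(L')\le B(X)(L'+R)^d$. It remains to note that $dR/L\to0$.
\end{proof}

\begin{Lemma}\label{lm:sys}
The wide pairs with $\ell(\lambda)\le2d$ and $\sys\Theta(\lambda,F)<\sigma$ have $\mathfrak m$-measure at most $\sigma L^{O(g)}$.
\end{Lemma}

\begin{proof}
A geodesic $\eta$ shorter than $\sigma$ satisfies $i(\eta,F)\le\sigma$. By the collar lemma, it also satisfies $i(\eta,\lambda)\le2L$. So the Jenkins--Strebel differential has a saddle connection of width at most $\sigma$ which crosses at most $2L$ cylinders. Its width is the absolute value of a nonzero linear form in the edge lengths and twists, with integer coefficients of size $O(L)$.

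There are $L^{O(g)}$ choices of the graph, the weights and the form. The coordinate space is cut out by equations with bounded integer coefficients. So, by Cramer's rule, the form has norm at least $g^{-O(g)}$ on it. Each choice therefore gives a set of measure at most $\sigma g^{O(g)}$.
\end{proof}

\begin{Proposition}\label{pr:all}
For fixed $t_0$, the image under $\Theta$ of the normalized restriction of $\mathfrak m$ to $\{t\le t_0\}$ is within $o(1)$ of $\mu_g$ in total variation. Moreover, $\mu_g(\sys<\sigma)\to0$.
\end{Proposition}

\begin{proof}
The set $\{t\le t_0\}$ has measure $b_g(d+t_0)^d\ge g^{-O(g)}$. By Lemmas~\ref{lm:stat} and~\ref{lm:sys}, all but a fraction $o(1)$ of it consists of wide pairs with systole at least $\sigma$. Put $L'=L(1+t_0/d)$. By injectivity, the normalized image of this part has density at most $N_X(L')/(b_gL'^d)$. By Lemma~\ref{lm:lattice}, it is bounded by $(1+o(1))\mu_g$ restricted to $\{\sys\ge\sigma\}$. Its mass is $1-o(1)$, and both claims follow.
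\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{th:types}]
It suffices to consider sequences $L=L_g$ and $\gamma=\gamma_g$, and we may pass to subsequences. Fix $\epsilon>0$ and put
$$
\Omega=\big\{X\ \big|\ \sys X\ge\sigma,\ \ s_X(L,\gamma)\le(1-\epsilon)\,c(\gamma)B(X)L^d/b_g\big\}.
$$
Let $\Psi(X)=\max\big(0,\,1-g^3\operatorname{dist}(X,\Omega)\big)$, where the distance is the Teichm\"uller distance. We may assume that $\int\Psi\,d\mu_g$ has a limit $\bar\psi$.

By Wolpert's inequality, all lengths change by a factor at most $e^{2r}$ over a distance $r$. In particular, $\Psi$ vanishes on $\{\sys<\sigma/2\}$. Applying Lemma~\ref{lm:add} to the union of two disjoint multicurves, we see that $\psi=\Psi\circ\Theta$ is slowly varying. By Proposition~\ref{pr:all}, it satisfies the hypothesis of Theorem~\ref{th:flat}.

Put $L'=L\exp(-2g^{-3})$. Choose $f$ close to $e^t\mathbf 1_{t\le0}$ in Theorem~\ref{th:flat}. We find that the $\mathfrak m$-average of $\psi$ over the pairs of type $\gamma$ with $\ell\le dL'/L$ tends to $\bar\psi$. All but a fraction $o(1)$ of these pairs are wide, by Lemmas~\ref{lm:lengths} and~\ref{lm:step}(c). By injectivity,
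$$
\int\Psi(X)\,s_X(L',\gamma)\,dX\ge(\bar\psi-o(1))\,c(\gamma)L^d .
$$
On the other hand, Wolpert's inequality gives
$$
s_X(L',\gamma)\le(1-\epsilon+o(1))\,c(\gamma)B(X)L^d/b_g
$$
on the support of $\Psi$. Hence $\bar\psi\le(1-\epsilon)\bar\psi$. So $\bar\psi=0$, and $\mu_g(\Omega)\to0$.

Since $\epsilon$ is arbitrary and $\mu_g(\sys<\sigma)\to0$, the positive part of the difference $c(\gamma)B(X)L^d/b_g-s_X(L,\gamma)$ has integral $o(c(\gamma)L^d)$. By Lemma~\ref{lm:mean}, the difference itself has integral $o(c(\gamma)L^d)$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:simple}]
Apply Theorem~\ref{th:types} to a non-separating simple closed curve, and use the first relation in \eqref{eq:freq}. By Lemma~\ref{lm:mean} and the second relation, the separating curves contribute $o(c(\gamma_{nonsep})L^d)$ to the integral.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:law}]
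Choose $M$ such that the $M$-admissible types have total frequency at least $1-\epsilon$ for large $g$. By Theorem~\ref{th:types}, the sum over these types of
$$
\big|s_X(L,\gamma)/(B(X)L^d)-c(\gamma)/b_g\big|
$$
tends to $0$ in $L^1(\mu_g)$. By Lemma~\ref{lm:lattice} and Proposition~\ref{pr:all}, we have $N_X(L)\le(1+o(1))B(X)L^d$ with probability tending to $1$. So the total variation distance is at most $2\epsilon$ with probability tending to $1$.
\end{proof}

\end{document}
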